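\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[hidelinks]{hyperref}
\usepackage[paper=a4paper, left=1.2in, right=1.2in, top=1.2in, bottom=1.2in]{geometry}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\K}{{\bf K}}
\newcommand{\p}[1]{\mathbb{P}\left( #1 \right)}
\newcommand{\n}[1]{\left\| #1 \right\|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Sharp noncommutative Khinchin inequalities]{Sharp noncommutative Khinchin inequalities\\ beyond even exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

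\begin{document}

\begin{abstract}
We determine the best constant in the noncommutative Khinchin inequality in the Schatten class $S_p$. We do so for all $p>2$ in the case of Steinhaus and complex Gaussian sums, and for all $p\in(2,3]\cup[4,\infty)$ in the case of Rademacher and real Gaussian sums. For $p\geq4$, the constants are the same as for scalar coefficients, which was known for even integers $p$. We also treat Gaussian mixtures and log-concave variables.
\end{abstract}

\maketitle

\section{Introduction}

The noncommutative Khinchin inequality of Lust-Piquard \cite{LP} describes the moments of a random sum of matrices in terms of two deterministic square functions, up to a factor independent of the number and the size of the matrices. For a complex matrix $x$, let $\|x\|_p=(\tr(x^*x)^{p/2})^{1/p}$ be its Schatten norm. Given $d\times d$ matrices $x_1,\dots,x_n$, we write throughout
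\[
R=\sum_{j=1}^n x_jx_j^*\qquad\text{and}\qquad C=\sum_{j=1}^n x_j^*x_j.
\]
Let $p>2$ and let $\xi_1,\xi_2,\dots$ be i.i.d.~copies of a symmetric real or complex random variable $\xi$ in $L_p$ with $\E|\xi|^2=1$. The sum $X=\sum_j\xi_jx_j$ satisfies $\E XX^*=R$ and $\E X^*X=C$, so Jensen's inequality gives
\[
\big(\E\|X\|_p^p\big)^{1/p}\geq\max\left\{\|R^{1/2}\|_p,\|C^{1/2}\|_p\right\}.
\]
The noncommutative Khinchin inequality is the reverse bound
\begin{equation}\label{eq:nck}
\Bigg(\E\Bigg\|\sum_{j=1}^n\xi_jx_j\Bigg\|_p^p\Bigg)^{1/p}\leq K\max\left\{\|R^{1/2}\|_p,\|C^{1/2}\|_p\right\}.
\end{equation}
Together with its counterpart for $p<2$ (see \cite{LP,LPP}), it underlies much of the theory of noncommutative $L_p$ spaces and martingales (see \cite{Pi,PX}). It is also a basic tool for random matrices (see \cite{MJCFT,vH}).

Let $\K_p(\xi)$ be the least $K$ for which \eqref{eq:nck} holds for all $n$, $d$ and $x_1,\dots,x_n$. The four classical choices of $\xi$ are a Rademacher variable $\e$, a standard real Gaussian $Z$, a Steinhaus variable $\zeta$ (uniform on the unit circle) and a standard complex Gaussian $W$. For scalar coefficients and $p>2$, the best constant is $(\E|Z|^p)^{1/p}$ for $\e$, by Haagerup's theorem \cite{Haa}, and $(\E|W|^p)^{1/p}=\Gamma(1+p/2)^{1/p}$ for $\zeta$ (see \cite{BC,KK}). For matrices, $\K_p(\e)$ is of order $\sqrt p$ (see \cite{Pi}), and Mackey, Jordan, Chen, Farrell and Tropp \cite{MJCFT} proved that $\K_p(\e)\leq\sqrt{p-1}$ for $p\geq3$. Buchholz \cite{B1,B2} found the exact values
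\begin{equation}\label{eq:buch}
\K_p(\e)=\K_p(Z)=(\E|Z|^p)^{1/p},\qquad p=4,6,8,\dots,
\end{equation}
and Haagerup and Musat \cite{HM} found the best constant in the inequality for $p=1$ when $\xi$ is $\zeta$ or $W$. The proof of \eqref{eq:buch} expands the trace into a sum over pairings, so it needs $p$ to be even. To our knowledge, none of the four constants has been determined for any other $p>2$.

This leaves the question whether matrix coefficients can do worse than scalar ones, and if so, by how much. We answer it for all $p>2$ for $\zeta$ and $W$, and for all $p>2$ outside the interval $(3,4)$ for $\e$ and $Z$. In that interval, we obtain only two-sided bounds for these two variables.

We follow the approach to Rosenthal-type extremal problems of Chasapis, Eskenazis and Tkocz \cite{CET}, which builds on \cite{U,ENT}. One views the summands as mixtures, conditions on one of the factors, and exchanges the summands one at a time for extremal ones with the same moments, justifying each exchange by counting sign changes. A theorem of Hein\"avaara \cite{Hei} makes this possible in Schatten classes, and it reduces the problem to Gaussian sums. With matrix coefficients, the moments of Gaussian sums are not explicit. Our main new step is to mix them as well, over a random covariance, which shows that an extremal covariance has rank one.

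\section{Results}

\subsection{The classical constants}

We begin with random signs.

\begin{theorem}\label{thm:real}
We have
\begin{equation}
\K_p(\e)=\K_p(Z)=\begin{cases}2^{1/p}, & 2<p\leq3,\\ (\E|Z|^p)^{1/p}, & p\geq4.\end{cases}
\end{equation}
For $3<p<4$, the two constants coincide and $\max\{2,\E|Z|^p\}\leq\K_p(\e)^p\leq p-1$.
\end{theorem}

In the rotationally invariant case, every exponent is covered.

\begin{theorem}\label{thm:complex}
We have
\begin{equation}
\K_p(\zeta)=\K_p(W)=\begin{cases}2^{1/p}, & 2<p\leq4,\\ \Gamma(1+p/2)^{1/p}, & p\geq4.\end{cases}
\end{equation}
\end{theorem}

In particular, all four constants tend to $\sqrt2$ as $p\to2^+$, although \eqref{eq:nck} holds with $K=1$ at $p=2$. Duality gives sharp constants for some $p<2$ as well. For $x=(x_1,\dots,x_n)$, put
\[
N_p(x)=\inf\Bigg\{\Big\|\Big(\sum_j y_jy_j^*\Big)^{1/2}\Big\|_p+\Big\|\Big(\sum_j z_j^*z_j\Big)^{1/2}\Big\|_p:\ x_j=y_j+z_j\Bigg\}.
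\]

\begin{corollary}\label{cor:dual}
Let $\xi\in\{\e,Z\}$ and $\frac32\leq p<2$, or let $\xi\in\{\zeta,W\}$ and $\frac43\leq p<2$. The best constant $K$ in the inequality $N_p(x)\leq K(\E\|\sum_j\xi_jx_j\|_p^p)^{1/p}$ is $2^{1-1/p}$.
\end{corollary}
\begin{proof}
Let $p'=p/(p-1)$. Under the pairing $\langle x,y\rangle=\sum_j\tr x_jy_j^*$, the norm $N_p$ is dual to the maximum in \eqref{eq:nck} with exponent $p'$. Since $\langle x,y\rangle=\E\tr(\sum_j\xi_jx_j)(\sum_j\xi_jy_j)^*$, H\"older's inequality shows that $K=\K_{p'}(\xi)=2^{1/p'}$ is admissible.

For sharpness, we use a standard example built from matrix units, $x_j=e_{0j}+e_{j0}$ for $1\leq j\leq n$. It satisfies, for every $p$,
\begin{equation}\label{eq:example}
R=C=\diag(n,1,\dots,1),\qquad \Bigg\|\sum_{j=1}^n\xi_jx_j\Bigg\|_p^p=2\Bigg(\sum_{j=1}^n|\xi_j|^2\Bigg)^{p/2}.
\end{equation}
For $p<2$, the last quantity has mean at most $2n^{p/2}$. Pairing $x$ with itself gives $N_p(x)\geq2n(n^{p'/2}+n)^{-1/p'}$. It remains to let $n\to\infty$.
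\end{proof}

\subsection{Gaussian sums and Gaussian mixtures}

The range $p\geq4$ rests on the following inequality, in which the maximum is improved to an average.

\begin{theorem}\label{thm:gauss}
Let $p\geq4$ and let $g_1,\dots,g_n$ be i.i.d.~standard Gaussian variables, real or complex. For all matrices $x_1,\dots,x_n$ of the same size,
\begin{equation}\label{eq:gauss}
\E\Bigg\|\sum_{j=1}^n g_jx_j\Bigg\|_p^p\leq\E|g_1|^p\cdot\frac{\tr R^{p/2}+\tr C^{p/2}}{2}.
\end{equation}
\end{theorem}

A Gaussian mixture is a random variable of the form $\sigma Z$, with $\sigma\geq0$ independent of $Z$.

\begin{corollary}\label{cor:mix}
If $p\geq4$ and $\xi$ is a Gaussian mixture in $L_p$ of variance $1$, then $\K_p(\xi)=(\E|\xi|^p)^{1/p}$.
\end{corollary}
\begin{proof}
The case $n=d=1$ gives the lower bound. Write $\xi_j=\sigma_jZ_j$, let $T$ be the block column with entries $x_1,\dots,x_n$, and let $D=\diag(\sigma_1I,\dots,\sigma_nI)$. By the Lieb--Thirring inequality (see \cite[Section IX.2]{Bh}),
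\[
\tr\Big(\sum_j\sigma_j^2x_j^*x_j\Big)^{p/2}=\tr(DTT^*D)^{p/2}\leq\tr D^p(TT^*)^{p/2}.
\]
The right hand side has mean $\E\sigma_1^p\cdot\tr C^{p/2}$. The same argument applies to the adjoints $x_j^*$. We conclude by using \eqref{eq:gauss} conditionally on the $\sigma_j$.
\end{proof}

\subsection{Interlacing tails}

For random variables $\xi,\eta$ with $\E|\xi|^2=\E|\eta|^2$, we write $\xi\prec\eta$ if there is $t_0>0$ such that $\p{|\eta|>t}-\p{|\xi|>t}$ is nonpositive for $0<t<t_0$ and nonnegative for $t>t_0$. For instance, $\e\prec Z$ and $\zeta\prec W$, with $t_0=1$.

\begin{theorem}\label{thm:swap}
Let $p\geq3$. Let $(\xi_j)$ and $(\eta_j)$ be two sequences of independent random variables in $L_p$, either all real and symmetric, or all complex and rotationally invariant. If $\xi_j\prec\eta_j$ for each $j$, then for all matrices $x_1,\dots,x_n$,
\begin{equation}
\E\Bigg\|\sum_{j=1}^n\xi_jx_j\Bigg\|_p^p\leq\E\Bigg\|\sum_{j=1}^n\eta_jx_j\Bigg\|_p^p.
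\end{equation}
\end{theorem}

\begin{corollary}\label{cor:logc}
Let $p\geq4$ and let $\xi$ be a real symmetric random variable of variance $1$. If $\xi\prec Z$, then $\K_p(\xi)=(\E|Z|^p)^{1/p}$. If $\xi$ has a log-concave density, then
\[
\K_p(\xi)\leq2^{-1/2}\Gamma(p+1)^{1/p},
\]
with equality for the two-sided exponential distribution.
\end{corollary}
\begin{proof}
The first assertion follows from Theorems \ref{thm:gauss} and \ref{thm:swap}, with the lower bound coming from the central limit theorem. For the second, let $\eta$ be two-sided exponential of variance $1$, so that $\p{|\eta|>t}=e^{-\sqrt2t}$. The function $\log\p{|\xi|>t}+\sqrt2t$ is concave on $[0,\infty)$ and vanishes at $0$. As the second moments agree, it either vanishes identically or changes sign once, from $+$ to $-$. Thus $\xi\prec\eta$. Finally, $\eta$ is a Gaussian mixture (with $\sigma^2$ exponential), so Corollary \ref{cor:mix} applies to it.
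\end{proof}

\section{Proof of Theorem \ref{thm:gauss}}

Let $q=p/2\geq2$. Let $\F$ be $\R$ or $\C$, according to the type of the Gaussian vector $g=(g_1,\dots,g_n)$. For $u\in\F^n$, set $x(u)=\sum_ju_jx_j$. For a positive semidefinite $n\times n$ matrix $S$ over $\F$, put $X_S=x(S^{1/2}g)$ and
\[
R(S)=\E X_SX_S^*=\sum_{i,j}S_{ij}x_ix_j^*,\qquad C(S)=\E X_S^*X_S=\sum_{i,j}S_{ij}x_j^*x_i.
\]
These sums also define $R(S)$ and $C(S)$ for every self-adjoint $S$. We shall compare the functions
\[
G(S)=\E\|X_S\|_p^p\qquad\text{and}\qquad U(S)=\tr R(S)^q+\tr C(S)^q.
\]
Both are continuous and homogeneous of degree $q$ on the positive semidefinite cone. We cannot compute $G$, but we can compute the effect of mixing on it.

\begin{lemma}\label{lm:mix}
Let $S$ be a bounded random positive semidefinite matrix whose law is invariant under conjugation by the linear isometries of $\F^n$. Then $\E G(S)=G(I)\,\E S_{11}^q$.
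\end{lemma}
\begin{proof}
Take $S$ independent of $g$. The laws of $S^{1/2}g$ and $g$ are invariant under isometries, so both are scale mixtures of the uniform distribution on the unit sphere. Hence there is a constant $c$ such that $\E F(S^{1/2}g)=c\,\E F(g)$ for every continuous, positively $p$-homogeneous function $F$ on $\F^n$. The choice $F(u)=|u_1|^p$ gives $c=\E S_{11}^q$, and the choice $F(u)=\|x(u)\|_p^p$ gives the lemma.
\end{proof}

We shall use $S=I+t\Delta$ with $t$ small and $\Delta$ defined as follows. Equip the real space of self-adjoint $n\times n$ matrices over $\F$ with the inner product $\tr AB$, and let $N$ be its dimension. Let $\Delta$ be uniform on its sphere of radius $\sqrt N$. The coordinates of $\Delta$ in an orthonormal basis are uncorrelated, with mean $0$ and variance $1$. Such a basis is also an orthonormal system in the complex Hilbert space of all $n\times n$ matrices. Using Bessel's inequality, we therefore have
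\begin{equation}\label{eq:Delta}
\E\Delta=0,\qquad\E(\tr B\Delta)^2=\tr B^2,\qquad\E\Big|\sum_{i,j}\Delta_{ij}z_{ij}\Big|^2\leq\sum_{i,j}|z_{ij}|^2
\end{equation}
for all self-adjoint $B$ over $\F$ and all complex numbers $z_{ij}$. In particular $\E\Delta_{11}^2=1$, and Lemma \ref{lm:mix} yields
\begin{equation}\label{eq:G}
\E G(I+t\Delta)=\left(1+\binom q2t^2\right)G(I)+o(t^2),\qquad t\to0.
\end{equation}

We next show that $U$ grows no faster than this. Its second derivative involves the kernel
\[
k(s,t)=\int_0^1\big(\lambda s+(1-\lambda)t\big)^{q-2}\dd\lambda=\frac{s^{q-1}-t^{q-1}}{(q-1)(s-t)},\qquad s,t>0.
\]

\begin{lemma}\label{lm:quartic}
Let $q\geq2$. Let $x_1,\dots,x_n$ be rectangular matrices for which $R=\diag(r_a)$ and $C=\diag(c_m)$ are diagonal and invertible. Set
\[
Q_R=\sum_{i,j}\sum_{a,b}k(r_a,r_b)\big|(x_ix_j^*)_{ab}\big|^2,\qquad Q_C=\sum_{i,j}\sum_{l,m}k(c_l,c_m)\big|(x_i^*x_j)_{lm}\big|^2.
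\]
Then $Q_R+Q_C\leq\tr R^q+\tr C^q$.
\end{lemma}
\begin{proof}
Let $\theta=q-2$ and $w_{am}=\sum_j|(x_j)_{am}|^2$, so that $\sum_mw_{am}=r_a$ and $\sum_aw_{am}=c_m$. Since $(r^\theta-c^\theta)(r-c)\geq0$ for $r,c>0$, we have
\begin{equation}\label{eq:rearr}
\sum_{a,m}w_{am}\big(r_a^\theta c_m+r_ac_m^\theta\big)\leq\sum_{a,m}w_{am}\big(r_a^{\theta+1}+c_m^{\theta+1}\big)=\tr R^q+\tr C^q.
\end{equation}
Note also that replacing each $x_j$ with $x_j^*$ interchanges $R$ with $C$, and $Q_R$ with $Q_C$.

\medskip
\noindent\emph{Case I: $\theta\geq1$.} By convexity, $k(s,t)\leq(s^\theta+t^\theta)/2$. The sum $\sum_{i,j}|(x_ix_j^*)_{ab}|^2$ is symmetric in $a,b$, so
\[
Q_R\leq\sum_{i,j}\tr R^\theta x_ix_j^*x_jx_i^*=\sum_i\tr R^\theta x_iCx_i^*=\sum_{a,m}w_{am}r_a^\theta c_m.
\]
We add the corresponding bound on $Q_C$ and apply \eqref{eq:rearr}.

\medskip
\noindent\emph{Case II: $0\leq\theta<1$.} By concavity, $k(s,t)\leq((s+t)/2)^\theta$. Consider the Euclidean space of complex arrays indexed by $(i,j,a,b)$, and let $L$ be the operator of multiplication by $(r_a+r_b)/2$ on it. For a complex vector $z=(z_m)$, let $D=\diag(z_m/c_m)$ and define an array $Jz$ by
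\[
(Jz)_{ijab}=(x_iDx_j^*)_{ab}.
\]
The linear map $J$ is an isometry, because
\[
|Jz|^2=\sum_{i,j}\tr x_iDx_j^*x_jD^*x_i^*=\tr CDCD^*=\sum_m|z_m|^2.
\]
Let $u_m=c_m^{-1}\sum_aw_{am}r_a$. In the same way,
\[
\sum_{i,j,a,b}r_a|(Jz)_{ijab}|^2=\sum_i\tr Rx_iDCD^*x_i^*=\sum_mu_m|z_m|^2.
\]
This also holds with $r_b$ in place of $r_a$, as $(x_iDx_j^*)^*=x_jD^*x_i^*$. Consequently, $J^*LJ=\diag(u_m)$. The function $t^\theta$ is operator concave, so $J^*L^\theta J\leq(J^*LJ)^\theta$ (see \cite[Section V.2]{Bh}). We evaluate both quadratic forms at $z=(c_m)$, for which $D=I$, and obtain
\[
Q_R\leq\sum_mc_m^2u_m^\theta.
\]
The tangent line bound $u_m^\theta\leq(1-\theta)c_m^\theta+\theta c_m^{\theta-1}u_m$ now gives
\[
Q_R\leq(1-\theta)\tr C^q+\theta\sum_{a,m}w_{am}r_ac_m^\theta.
\]
Again we add the corresponding bound on $Q_C$ and apply \eqref{eq:rearr}.
\end{proof}

\begin{lemma}\label{lm:U}
For arbitrary $x_1,\dots,x_n$, we have
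\begin{equation}\label{eq:U}
\E U(I+t\Delta)\leq\left(1+\binom q2t^2\right)U(I)+o(t^2),\qquad t\to0.
\end{equation}
\end{lemma}
\begin{proof}
We may assume that some $x_j$ is nonzero. The function $U$ does not change if we regard the $x_j$ as operators from the range of $C$ to the range of $R$. In orthonormal eigenbases of these two spaces, the hypotheses of Lemma \ref{lm:quartic} hold.

We recall the Daleckii--Krein formula (see \cite[Theorem V.3.3]{Bh}). For a $C^1$ function $f$ and a Hermitian matrix $A$ with spectral projections $P_s$, the derivative of $A\mapsto f(A)$ in a Hermitian direction $H$ is
\begin{equation}\label{eq:DK}
\sum_{s,s'}\frac{f(s)-f(s')}{s-s'}P_sHP_{s'},
\end{equation}
where the quotient means $f'(s)$ if $s=s'$. Differentiating $\frac{\dd}{\dd t}\tr(R+tH)^q=q\tr(R+tH)^{q-1}H$ with its help, we get
\[
\tr(R+tH)^q=\tr R^q+qt\tr R^{q-1}H+\binom q2t^2\sum_{a,b}k(r_a,r_b)|H_{ab}|^2+O(|t|^3),
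\]
uniformly for $H$ in bounded sets. For $H=R(\Delta)$, \eqref{eq:Delta} gives $\E H=0$ and $\E|H_{ab}|^2\leq\sum_{i,j}|(x_ix_j^*)_{ab}|^2$. Thus
\[
\E\tr R(I+t\Delta)^q\leq\tr R^q+\binom q2t^2Q_R+O(|t|^3).
\]
The same holds for $C$, and Lemma \ref{lm:quartic} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Assume that some $x_j$ is nonzero and fix $\delta>0$. By homogeneity and compactness, the maximum
\[
M=\max_{S\geq0,\ S\neq0}\ \frac{G(S)}{U(S)+\delta(\tr S)^q}>0
\]
is attained at some $S_0$ with $\tr S_0=1$. We claim that $S_0$ has rank one.

For small $t$, let $S_t=S_0^{1/2}(I+t\Delta)S_0^{1/2}$. The functions $S\mapsto G(S_0^{1/2}SS_0^{1/2})$ and $S\mapsto U(S_0^{1/2}SS_0^{1/2})$ are the functions $G$ and $U$ associated with the matrices $y_j=x(S_0^{1/2}e_j)$. Indeed, $y(S^{1/2}g)=x(S_0^{1/2}S^{1/2}g)$, and the Gaussian vector $S_0^{1/2}S^{1/2}g$ has covariance $S_0^{1/2}SS_0^{1/2}$. Hence \eqref{eq:G}, \eqref{eq:U} and \eqref{eq:Delta} give, respectively,
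\begin{align*}
\E G(S_t)&=G(S_0)+\tbinom q2t^2\,G(S_0)+o(t^2),\\
\E U(S_t)&\leq U(S_0)+\tbinom q2t^2\,U(S_0)+o(t^2),\\
\E(\tr S_t)^q&=\E(1+t\tr S_0\Delta)^q=1+\tbinom q2t^2\tr S_0^2+o(t^2).
\end{align*}
We have $G(S_t)\leq M(U(S_t)+\delta(\tr S_t)^q)$, with equality at $t=0$. Taking expectations and comparing the terms of order $t^2$, we find that
\[
M\big(U(S_0)+\delta\big)=G(S_0)\leq M\big(U(S_0)+\delta\tr S_0^2\big).
\]
Thus $\tr S_0^2\geq1=(\tr S_0)^2$, which proves the claim.

Write $S_0=uu^*$. Then $X_{S_0}$ has the distribution of $g_1x(u)$, so
\[
G(S_0)=\E|g_1|^p\,\|x(u)\|_p^p\qquad\text{and}\qquad U(S_0)=2\|x(u)\|_p^p.
\]
It follows that $M\leq\frac12\E|g_1|^p$, and in particular $G(I)\leq\frac12\E|g_1|^p\,(U(I)+\delta n^q)$. Letting $\delta\to0$ gives \eqref{eq:gauss}.
\end{proof}

\begin{remark}
Identity \eqref{eq:G} reflects the classical fact that $G$ is an eigenfunction of the invariant differential operators on the cone of positive definite matrices (see \cite{FK}). In this language, Lemma \ref{lm:U} says that $U$ is a supersolution, and the last proof is a maximum principle.
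\end{remark}

\section{Proof of Theorems \ref{thm:real}, \ref{thm:complex} and \ref{thm:swap}}

\subsection{Exchanging the summands}

After conditioning, the exchange of one summand involves only two matrices. We can therefore use the following result.

\begin{theorem}[Hein\"avaara, \cite{Hei}]\label{thm:Hei}
Let $1\leq p<\infty$ and let $a,b$ be $d\times d$ matrices. There are real functions $u,v\in L_p[0,1]$ such that $\|sa+tb\|_p=\|su+tv\|_{L_p}$ for all real $s,t$.
\end{theorem}

The scalar case of the next lemma is well known (see, e.g., \cite{FHJSZ}).

\begin{lemma}\label{lm:convex}
For $p\geq3$ and matrices $a,b$, the function
\[
\psi(s)=\tfrac12\big(\|b+\sqrt s\,a\|_p^p+\|b-\sqrt s\,a\|_p^p\big)
\]
is nondecreasing and convex on $[0,\infty)$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:Hei} and integration, we may assume that $a,b$ are real numbers. Let $h(t)=\psi(t^2)$. As $p\geq3$, the function $h''$ is nonnegative, even and convex, hence nondecreasing on $[0,\infty)$. Since $h'(0)=0$, it follows that $2\psi'(t^2)=h'(t)/t$ is nonnegative and nondecreasing for $t>0$.
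\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:swap}]
We argue as in \cite[Section 4]{CET}. Take the two sequences independent of each other, and replace $\xi_j$ with $\eta_j$ for one index $j$ at a time. These two variables have the distributions of $\e\omega|\xi_j|$ and $\e\omega|\eta_j|$, with independent factors, where $\omega=1$ in the real case and $\omega$ is a Steinhaus variable in the complex case. Condition on $\omega$ and on the sum $b$ of the other terms, and let $\psi$ be as in Lemma \ref{lm:convex} with $a=\omega x_j$. We need to show that $\E\psi(|\xi_j|^2)\leq\E\psi(|\eta_j|^2)$.

Let $\phi(s)=\p{|\eta_j|^2>s}-\p{|\xi_j|^2>s}$. The second moments agree, so $\int_0^\infty\phi=0$ and
\[
\E\psi(|\eta_j|^2)-\E\psi(|\xi_j|^2)=\int_0^\infty\psi'(s)\phi(s)\,\dd s=\int_0^\infty\big(\psi'(s)-\psi'(t_0^2)\big)\phi(s)\,\dd s.
\]
Both factors in the last integrand are nonpositive for $s<t_0^2$ and nonnegative for $s>t_0^2$, so the integral is nonnegative.
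\end{proof}

\subsection{Exponents below $4$}

In this range we adapt the exchangeable pairs argument of \cite{MJCFT} and its Gaussian version (see \cite{vH}). We finish with operator concavity where those proofs use H\"older's inequality.

\begin{lemma}\label{lm:low}
For $2<p\leq4$, we have $\K_p(\e)^p\leq\max\{2,p-1\}$ and $\K_p(W)^p\leq2$.
\end{lemma}
\begin{proof}
We first record that for $0<\alpha\leq1$ and real $s\neq t$,
\begin{equation}\label{eq:scalar}
\frac{s|s|^\alpha-t|t|^\alpha}{s-t}\leq|s|^\alpha+|t|^\alpha.
\end{equation}
Indeed, for $s>t$ this says that $s|t|^\alpha\geq t|s|^\alpha$. That is clear if $s\geq0\geq t$, and otherwise follows because $r^{\alpha-1}$ is nonincreasing in $r>0$.

Let $f(s)=s|s|^{p-2}$, let $f[s,t]$ be its divided difference, and let $\kappa=\max\{1,\frac{p-1}2\}$. Then
\begin{equation}\label{eq:divided}
f[s,t]\leq\kappa\big(|s|^{p-2}+|t|^{p-2}\big),
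\end{equation}
by \eqref{eq:scalar} if $p\leq3$, and by the convexity of $f'$ if $p\geq3$.

For a matrix $x$, let $\hat x=\left[\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right]$. Put $A_j=\hat x_j$ and $V=\sum_jA_j^2=R\oplus C$. With $\xi=\e$ or $\xi=W$, let $X=\sum_j\xi_jx_j$ and $Y=\hat X$. Then $\tr|Y|^p=2\|X\|_p^p$ and $\E Y^2=V$. Since $t^{p/2-1}$ is operator concave, we have $\E|Y|^{p-2}\leq V^{p/2-1}$, so
\[
\E\tr V|Y|^{p-2}\leq\tr R^{p/2}+\tr C^{p/2}.
\]
It thus suffices to bound $\E\tr|Y|^p=\E\tr Yf(Y)$ by $2\kappa\,\E\tr V|Y|^{p-2}$ when $\xi=\e$, and by $2\,\E\tr V|Y|^{p-2}$ when $\xi=W$.

\medskip
\noindent\emph{Case I: $\xi=\e$.} Let $B,B'$ be Hermitian matrices with spectral projections $P_s,P'_t$. Multiplying \eqref{eq:divided} by $(s-t)^2\tr P_sP'_t\geq0$ and summing, we obtain
\[
\tr(B-B')\big(f(B)-f(B')\big)\leq\kappa\tr(B-B')^2\big(|B|^{p-2}+|B'|^{p-2}\big).
\]
Take $B=Y$ and $B'=Y-2\e_jA_j$. Changing the sign of $\e_j$ interchanges these two matrices, so taking expectations gives
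\[
4\,\E\,\e_j\tr A_jf(Y)\leq8\kappa\,\E\tr A_j^2|Y|^{p-2}.
\]
Summation over $j$ yields the required bound.

\medskip
\noindent\emph{Case II: $\xi=W$.} Let $\Omega=I\oplus(-I)$. We can write $Y=2^{-1/2}\sum_j(Z_jA_j+Z'_j\,i\Omega A_j)$ with independent standard real Gaussians $Z_j,Z_j'$, and the matrices $i\Omega A_j$ are Hermitian. Let $P_s$ be the spectral projections of $Y$. Gaussian integration by parts and \eqref{eq:DK} give
\[
\E\tr Yf(Y)=\frac12\sum_j\E\sum_{s,t}f[s,t]\Big(\|P_sA_jP_t\|_2^2+\|P_s\Omega A_jP_t\|_2^2\Big).
\]
As $\Omega Y=-Y\Omega$, the spectrum of $Y$ is symmetric and $P_s\Omega=\Omega P_{-s}$. The total coefficient of $\|P_sA_jP_t\|_2^2$ is therefore
\[
\frac{f[s,t]+f[-s,t]}2=\frac{|s|^p-|t|^p}{s^2-t^2}\leq|s|^{p-2}+|t|^{p-2}.
\]
Here we applied \eqref{eq:scalar} to $s^2,t^2$ with $\alpha=p/2-1$, and the bound extends to $s^2=t^2$ by continuity. Finally,
\[
\sum_j\sum_{s,t}\big(|s|^{p-2}+|t|^{p-2}\big)\|P_sA_jP_t\|_2^2=2\tr V|Y|^{p-2}.\qedhere
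\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:real} and \ref{thm:complex}]
Replacing each $x_j$ with $m$ copies of $x_j/\sqrt m$ preserves $R$ and $C$. Hence, by the central limit theorem and Fatou's lemma,
\begin{equation}\label{eq:clt}
\K_p(Z)\leq\K_p(\e)\qquad\text{and}\qquad\K_p(W)\leq\K_p(\zeta).
\end{equation}
For $p\geq3$, both are equalities by Theorem \ref{thm:swap}.

In example \eqref{eq:example}, Jensen's inequality gives $\E\|\sum_j\xi_jx_j\|_p^p\geq2n^{p/2}$, while $\tr R^{p/2}=\tr C^{p/2}=n^{p/2}+n$. Letting $n\to\infty$, and also considering $n=d=1$, we see that for all $p>2$,
\[
\K_p(Z)^p\geq\max\{2,\E|Z|^p\}\qquad\text{and}\qquad\K_p(W)^p\geq\max\{2,\Gamma(1+p/2)\}.
\]
Together with \eqref{eq:clt}, this gives all the lower bounds.

The upper bounds follow from Theorem \ref{thm:gauss} for $p\geq4$, and from Lemma \ref{lm:low} for $3\leq p\leq4$. For $2<p<3$, write $\zeta_j$ in distribution as $\e_j\zeta_j$ and condition on the $\zeta_j$. The matrices $\zeta_jx_j$ have the same $R$ and $C$ as the $x_j$, so $\K_p(\zeta)\leq\K_p(\e)\leq2^{1/p}$ by Lemma \ref{lm:low}. In view of \eqref{eq:clt}, this finishes the proof.
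\end{proof}

\section{Further directions}

\subsection{Random signs for $3<p<4$}
We have not determined $\K_p(\e)$ in this interval. We conjecture that $\K_p(\e)^p=\max\{2,\E|Z|^p\}$, with a transition at $p\approx3.38$. Lemma \ref{lm:quartic} fails for $q<2$: if the $x_j$ are the standard basis columns of $\C^n$, then $Q_R=n^2$, whereas $\tr R^q+\tr C^q=n+n^q$. A proof along the lines of Section 3 would thus need a different comparison function.

\subsection{Smaller exponents and other algebras}
For Steinhaus sums, \cite{HM}, Theorem \ref{thm:complex} and Corollary \ref{cor:dual} give the best constant for every $p\geq1$ outside the interval $(1,\frac43)$. It would be interesting to fill this gap. Our results pass from matrices to $S_p$ by approximation. We have not addressed general von Neumann algebras, where one would first need a version of Lemma \ref{lm:convex}.

\end{document}
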